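\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\E}{\operatorname{\mathbf E}}
\renewcommand{\Pr}{\operatorname{\mathbf{Pr}}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\sm}{\operatorname{smax}}
\newcommand{\F}{\mathcal F}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\RP}{\mathrm{RP}}
\newcommand{\FIRM}{\mathrm{FIRM}}
\newcommand{\MASK}{\mathrm{MASK}}
\newcommand{\IDLE}{\mathrm{IDLE}}
\newcommand{\PRED}{\mathrm{PRED}}

\begin{document}

\title{The welfare of obviously strategyproof auctions\\ in downward-closed environments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the welfare that an obviously strategyproof (OSP) mechanism can guarantee for $n$ single-parameter bidders under an arbitrary downward-closed constraint. Ascending clock auctions achieve the ratio $\Theta(\log n/\log\log n)$. We show that general OSP mechanisms do exponentially better, but cannot achieve a constant.
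\begin{itemize}
\item Independent priors. We give an OSP mechanism with ratio $O(\log\log n/\log\log\log n)$.
\item Prior-free auctions. We give a randomized OSP mechanism with ratio $O(\log\log n)$ on every value profile.
\item Lower bound. There are environments with i.i.d.\ values in which every randomized OSP mechanism, with any payments, has ratio $\Omega(\log\log n/\log\log\log n)$.
\end{itemize}
Both mechanisms come from a decomposition of the benchmark. We split the optimal welfare according to how well an observer with limited information can predict the winners. A descending clock competes against the predictable part, and random prices compete against the rest.
\end{abstract}

\section{Introduction}

In a truthful auction no bidder gains by lying, but a bidder may need a careful case analysis to see this. Obvious strategyproofness~\cite{Li17} asks that it be visible from a comparison of the worst outcome of honest play with the best outcome of a deviation. A basic question is how much welfare this stronger requirement costs. In particular, can randomization or a prior reduce the loss to a constant factor in every downward-closed environment? The question was recently answered for ascending clock auctions~\cite{Tight26}. That answer does not cover general OSP mechanisms, which may also run descending clocks.

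We approach the general question with the method of Chen, Gravin and Lu~\cite{CGL}, developed for revenue maximization. They treat the benchmark as something the designer may vary, write an inconvenient benchmark as a sum, and give each summand its own auction. In our setting the useful summands are not ranges of values. They are defined by an auxiliary prediction experiment.

There are $n$ bidders and a public downward-closed family $\F$ of sets that can be served together. Bidder $i$ has a private value $v_i\ge0$ for service and quasilinear utility. Values belong to a finite set, on which none of our bounds depend. Bidders who belong to no feasible set can be ignored. We consider two settings.
\begin{itemize}
\item Independent priors. The values are drawn independently from known distributions.
\item Prior-free auctions. The values are arbitrary. A guarantee here also holds for every correlated prior.
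\end{itemize}

\subsection{Mechanisms and Competitive Analysis}

A deterministic mechanism is a finite extensive-form game with a prescribed strategy for each value of each bidder. It is \emph{OSP} if, wherever a deviation first departs from the prescribed strategy, the worst utility from following that strategy is at least the best utility from deviating. A randomized OSP mechanism is a distribution over deterministic ones.

Our target is $\OPT(v)=\max_{A\in\F}\sum_{i\in A}v_i$. A mechanism is \emph{$\lambda$-competitive} against a benchmark $f$ if its expected welfare is at least $f/\lambda$. In the prior-free setting this must hold for every profile. Under a prior both sides are averaged, and we write $\OPT=\E[\OPT(v)]$.

Apart from one use of the English auction, our mechanisms give each bidder one of three roles.
\begin{itemize}
\item A \emph{sampled} bidder reports her value, is not served, and pays nothing.
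\item An \emph{ascending} bidder is asked once whether $v_i\ge p$. If she says no, she is not served. If she says yes, she may be served at price $p$. An unserved bidder pays nothing.
\item A \emph{descending} bidder is asked whether $v_i\ge p$ for a decreasing sequence of thresholds. At her first yes she is irrevocably served, for free. If she never says yes, she is not served and receives the last threshold as compensation (zero if she was never asked).
\end{itemize}
Honest play is plainly obviously dominant in the first two roles. In the third, saying yes gives utility $v_i$. If $v_i\ge p$, no continuation after saying no gives more. If $v_i<p$, every honest continuation gives at least $v_i$. Thus these mechanisms are OSP and individually rational. The third role pays losers, as the procurement clocks of~\cite{MS20} do.

\subsection{Results and Techniques}

The table lists the competitive ratios against $\OPT$.

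\begin{center}
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|c|c|c|}
\hline
 & Independent priors & Prior-free\\ \hline
Previous upper bounds~\cite{Tight26} & $O\big(\frac{\log n}{\log\log n}\big)$ & $O\big(\frac{\log n}{\log\log n}\big)$\\ \hline
Our upper bounds & $O\big(\frac{\log\log n}{\log\log\log n}\big)$ & $O(\log\log n)$\\ \hline
Our lower bounds & $\Omega\big(\frac{\log\log n}{\log\log\log n}\big)$ & $\Omega\big(\frac{\log\log n}{\log\log\log n}\big)$\\ \hline
\end{tabular}
\end{center}

This settles the order of the ratio for independent priors and rules out a constant in both settings. In the prior-free setting a factor of $\log\log\log n$ remains open. All results are information-theoretic: we make no claim about running time, and we do not optimize constants.

We combine mechanisms through the following lemma, whose proof applies to OSP mechanisms and welfare without change.

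\begin{lemma}[Decomposition lemma~\cite{CGL}]\label{le:sum}
If OSP mechanisms are $\lambda_1$- and $\lambda_2$-competitive against $f_1$ and $f_2$, then some OSP mechanism is $(\lambda_1+\lambda_2)$-competitive against $f_1+f_2$.
\end{lemma}
\begin{proof}
Run the $k$-th mechanism with probability $\lambda_k/(\lambda_1+\lambda_2)$.
\end{proof}

The work lies in choosing $f_1$ and $f_2$. After rounding there are $L=O(\log n)$ value levels. A descending clock can visit all of them, but it must commit to every bidder it finds, and an unexpected commitment can ruin later ones. A random price needs no commitment, but hits the right level only with probability $1/L$. We show that winners whose predicted chance of winning is below roughly $1/L$ have enough substitutes for random prices to work. Committing to any other winner costs only $O(\log L)$ bits of information. Since the clock descends, these bits can damage only bidders of equal or smaller value, and the losses form a geometric series.

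\subsection{Related Work}

Li~\cite{Li17} introduced OSP and characterized it for binary allocation by personal clocks. Ferraioli, Penna and Ventre~\cite{FPV21} related OSP to two-way greedy algorithms, and proved an $\Omega(\sqrt{\log n})$ lower bound for deterministic prior-free mechanisms. Lemma~\ref{le:tests} is a weak form of these characterizations. Ron and Schoepflin~\cite{RS25} studied randomized OSP mechanisms for multi-unit and combinatorial auctions. We know of no earlier super-constant lower bound for randomized OSP mechanisms with unrestricted payments in our setting.

Clock auctions were developed by Milgrom and Segal~\cite{MS20}, and their worst-case welfare was studied in~\cite{DGR17,CGS22}. Feldman, Gkatzelis, Gravin and Schoepflin~\cite{FGGS} obtained the ratio $O(\log\log k)$ for $k$ maximal feasible sets, by splitting the benchmark into low and high values. The closest work is~\cite{Tight26}, which gives matching bounds for ascending clock auctions with randomization or priors. Our proofs do not use its results.

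Several of our tools come from other problems. Rubinstein~\cite{Rub16} used potential functions to control commitments under downward-closed constraints, and Rubinstein and Singla~\cite{RS26} studied the principle of making large decisions first. We hide a planted set in noise and resample it, as in the proof of the spread lemma by Mossel, Niles-Weed, Sun and Zadik~\cite{MNSZ}. We bound overfitting by mutual information, following Russo and Zou~\cite{RZ16}. Each level of our lower bound uses the gap between a binomial mean and a maximum of binomials, as in Babaioff, Immorlica and Kleinberg~\cite{BIK07}.

\section{Price grids}

In a \emph{grid instance} the values belong to $\{0,w_L,\dots,w_1\}$, where $w_{j+1}=w_j/2$. We take $L$ to be the larger of $\lceil\log_2(8n)\rceil+1$ and a sufficiently large constant. A mechanism built from our three roles with grid thresholds can also be run on unrounded values.

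\begin{lemma}\label{le:grid}
In either setting, if such mechanisms are $\lambda$-competitive on grid instances, then there is a $(16\lambda+2)$-competitive OSP mechanism for all instances.
\end{lemma}
\begin{proof}
Sample each bidder with probability $1/2$, and let $w_1$ be the optimal welfare of the sample $S$. Stop if $w_1=0$. Round the other values down to the grid, obtaining $\hat v$, and run the grid mechanism on those bidders.

Fix $v$ and an optimal set $A$. We have $\hat v_i\ge(\min(v_i,w_1)-w_L)/2$ and $nw_L\le\OPT(v)/8$. Therefore
\[
2\,\OPT(\hat v)\ge\min\{v(A\cap S),v(A\setminus S)\}-\OPT(v)/8 .
\]
The second moment of $v(A\cap S)-v(A\setminus S)$ is at most $v_{\max}\OPT(v)$. So the expected minimum is at least
\[
\tfrac12\OPT(v)-\tfrac12\sqrt{v_{\max}\OPT(v)}\ge\tfrac14(\OPT(v)-v_{\max}).
\]
Hence $\OPT(v)\le16\E_S[\OPT(\hat v)]+2v_{\max}$. The English auction is OSP and has welfare $v_{\max}$. Apply Lemma~\ref{le:sum}.
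\end{proof}

Both upper bounds use the \emph{random price mechanism}. It draws independent uniform levels $J_i\in[L]$, offers $w_{J_i}$ to bidder $i$ in the ascending role, and serves a feasible set with the largest sum of accepted prices. Let $\RP$ be the expectation of that sum, which is at most the expected welfare.

We write $I$ for mutual information and $\KL$ for relative entropy, with natural logarithms. For nonnegative numbers $x_\ell$ we will use
\begin{equation}\label{eq:geo}
\sum_j w_j\sum_{\ell\le j}x_\ell\le2\sum_\ell w_\ell x_\ell .
\end{equation}

\section{Independent priors}

\begin{theorem}\label{th:bayes}
For independent values and any downward-closed $\F$, there is a deterministic OSP mechanism with competitive ratio $O(\log\log n/\log\log\log n)$.
\end{theorem}

Consider a grid instance. Order the pairs $e=(i,j)$ by increasing $j$, breaking ties by $i$. Put $w_e=w_j$ and $f_e=\Pr[v_i=w_j\mid v_i\le w_j]$, with $f_e=0$ if the condition has probability zero. Let
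\[
h=\frac1{2L},\qquad \theta=\frac{\ln\ln L}{8\ln L}.
\]

We define the benchmarks by an imaginary experiment. Draw independent bits $a_e$ with means $f_e$. Give bidder $i$ the value $w_j$ for the smallest $j$ with $a_{(i,j)}=1$, or zero if there is none. These values follow the prior. Choose an optimal set by a fixed rule, and let $A$ consist of the pairs $(i,j)$ such that $i$ is in this set and has value $w_j$.

An observer receives a binary signal $y_e$ for each pair in turn. Before receiving $y_e$ she computes
\[
g_e=\Pr[a_e=1\mid y_{<e}],\qquad \pi_e=\Pr[e\in A\mid y_{<e}]\le g_e .
\]
The signal is generated with fresh randomness as follows.
\begin{itemize}
\item The pair is \emph{idle} if $\pi_e=0$ or $g_e>f_e/\theta$. Then $y_e=0$.
\item Otherwise it is \emph{firm} if $\pi_e\ge hg_e$. Then $y_e=1$ with probability $\theta$ if $e\in A$, and $y_e=0$ if $e\notin A$.
\item Otherwise it is \emph{masked}. Then $y_e=1$ with probability $\theta$ if $e\in A$, and with probability $\theta ha_e$ if $e\notin A$.
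\end{itemize}
A positive signal implies $a_e=1$, so all later pairs of that bidder are idle. Let $\FIRM$, $\MASK$ and $\IDLE$ be the expected sums of $w_e\pi_e$ over pairs of the three kinds. Since $\E\pi_e=\Pr[e\in A]$,
\[
\OPT=\FIRM+\MASK+\IDLE .
\]

\begin{lemma}\label{le:firm}
A descending mechanism has expected welfare at least $\theta\cdot\FIRM$.
\end{lemma}
\begin{proof}
The mechanism generates signals with the same law as in the experiment. At idle and masked pairs it uses its own coins. At a firm pair $e=(i,j)$ it needs a positive signal with conditional probability $\theta\pi_e\le f_e$. Let $p$ be the probability that the real value satisfies $v_i\ge w_j$, given the earlier signals. With probability $\theta\pi_e/p$ the mechanism asks whether $v_i\ge w_j$, and it sets $y_e=1$ exactly when it asks and hears yes.

This is possible because $p\ge f_e$. Indeed, all earlier signals of bidder $i$ are zero. By independence, the likelihood of the earlier signals is constant on $v_i\le w_j$. Hence $1-p\le\Pr[v_i<w_j\mid v_i\le w_j]=1-f_e$.

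The final signal sequence has positive probability in the experiment, where all firm pairs with positive signals belong to $A$. So the served set is feasible. Its expected welfare is at least $\E\sum_{e\text{ firm}}w_ey_e=\theta\cdot\FIRM$.
\end{proof}

\begin{lemma}\label{le:mask}
$\RP\ge\theta\cdot\MASK$.
\end{lemma}
\begin{proof}
Let $B=\{(i,J_i):v_i\ge w_{J_i}\}$ be the accepted offers. We again generate signals with the law of the experiment, now so that a masked pair has a positive signal only if it belongs to $B$. Other signals use auxiliary coins.

At a masked pair $e=(i,j)$ the required conditional probability is at most $2\theta hg_e\le f_e/L$. All earlier signals of $i$ are zero, so the likelihood of the earlier signals, as a function of $(v_i,J_i)$, is largest when $J_i=j$. Thus
\[
\Pr[e\in B\mid y_{<e}]\ge\Pr[e\in B]=\Pr[v_i\ge w_j]/L\ge f_e/L,
\]
and we can thin this event to the required probability.

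Finally draw $A$ from its conditional law in the experiment, given all signals. The masked pairs in $A$ with positive signals form a feasible collection of accepted offers. Their expected weight is $\theta\cdot\MASK$.
\end{proof}

\begin{lemma}\label{le:idle}
$\IDLE\le\OPT/2$.
\end{lemma}
\begin{proof}
For Bernoulli laws, $\KL(g\|f)\ge g\ln(g/f)-g$. Therefore
\begin{equation}\label{eq:idle}
(\ln(1/\theta)-1)\,\E[\pi_e\mathbf 1_{e\text{ idle}}]\le\E\KL(g_e\|f_e)=I(a_e;y_{<e}).
\end{equation}
Put $c_e=I(a_{>e};y_e\mid y_{<e},a_e)$. The chain rule and independence of the bits give
\[
I(a_{>e};y_{\le e})\le I(a_{>e};y_{<e},a_e)+c_e
=I(a_{\ge e};y_{<e})-I(a_e;y_{<e})+c_e .
\]
By telescoping, $\sum I(a_e;y_{<e})\le\sum c_e$ over every prefix of the order.

To bound $c_e$, compare the law of $y_e$ given all bits and earlier signals with a reference law that depends only on $(y_{<e},a_e)$. There is no cost if $a_e=0$ or $e$ is idle. For a masked pair use the Bernoulli law with mean $\theta h$. The expected divergence given $y_{<e}$ is at most $\theta\pi_e\ln(1/h)$. For a firm pair use the mean $\theta\pi_e/g_e$. The expected divergence is at most
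\[
\theta\pi_e\ln(g_e/\pi_e)-g_e\ln(1-\theta\pi_e/g_e)\le\theta\pi_e(\ln(1/h)+2).
\]
So $c_e\le\theta(\ln(2L)+2)\Pr[e\in A]$. Sum \eqref{eq:idle} over level $j$, apply the prefix bound at the end of that level, and use \eqref{eq:geo}. For large $L$ we get
\[
\IDLE\le\frac{2\theta(\ln(2L)+2)}{\ln(1/\theta)-1}\,\OPT\le\frac{\OPT}2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:bayes}]
We have $\OPT\le2\,\FIRM+2\,\MASK$. Lemmas~\ref{le:sum}, \ref{le:firm} and~\ref{le:mask} give the ratio $4/\theta$ on grids. Apply Lemma~\ref{le:grid} and fix the best outcome of the coins.
\end{proof}

\section{Prior-free auctions}

\begin{theorem}\label{th:free}
For any downward-closed $\F$, there is a randomized OSP mechanism that is $O(\log\log n)$-competitive on every value profile.
\end{theorem}

We first fix an arbitrary, possibly correlated, prior on grid profiles, and remove it at the end by the minimax theorem. The observer will produce a set of candidates for each level. A descending mechanism will then use a sample to decide which candidates are safe to serve.

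Let $A$ be an optimal set chosen by a fixed rule. Put $A_j=\{i\in A:v_i=w_j\}$ and $X_j=\{i:v_i\ge w_j\}$. In this section
\[
L\ge2000,\qquad\theta=\frac1{2000\ln L},\qquad\beta=\frac{4\theta}L .
\]
A \emph{$p$-sample} of a set contains each element independently with probability $p$.

\subsection{The benchmark $\PRED$}

Let $H$ be a $\frac12$-sample of the bidders. Independently for each $j$, let $P_j$ be a $\theta$-sample of $H\cap A_j$, let $R_j$ be a $\beta$-sample of $H\cap X_j$, and form the \emph{list} $Y_j=P_j\cup R_j$. The observer's view at level $j$ is
\[
O_j=\big(H,\ (H\cap X_\ell)_{\ell>j},\ Y_1,\dots,Y_j\big).
\]
Let $O_j^{-i}$ be this view with bidder $i$ deleted from every set. Define the candidates and the benchmark by
\[
C_j=\big\{i:\Pr[i\in A_j\mid i\in X_j,\,O_j^{-i}]\ge1/L\big\},\qquad
\PRED=\sum_jw_j\E|C_j\cap A_j| .
\]
A probability conditioned on a null event is taken to be zero. Thus $C_j$ can be computed from the values in $H$ and any sequence of $j$ lists. Two facts follow from the definition. The pair consisting of $v$ and the indicator of $i\in C_j$ is independent of bidder $i$'s own sampling coins, and
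\begin{equation}\label{eq:size}
\E|C_j\cap X_j|\le L\cdot\E|C_j\cap A_j| .
\end{equation}

\begin{lemma}\label{le:unpred}
$\RP\ge\frac\theta4(\OPT-5\,\PRED)$.
\end{lemma}
\begin{proof}
By the two facts,
\begin{equation}\label{eq:lists}
\E|P_j|=\tfrac\theta2\E|A_j|,\qquad
\E|Y_j\cap C_j|\le\tfrac{\theta+\beta L}2\E|C_j\cap A_j|=\tfrac{5\theta}2\E|C_j\cap A_j|.
\end{equation}
We also claim that
\begin{equation}\label{eq:noise}
\Pr[i\in R_j\mid O_j]\ge1/2\qquad\text{for }i\in Y_j\setminus C_j .
\end{equation}
If $i$ is on an earlier list, then $v_i>w_j$ and $i\notin P_j$. Otherwise condition on $O_j^{-i}$ and $i\in H\cap X_j$. The probability that $i$ is first listed at level $j$ is at least $\beta(1-\theta)(1-\beta)^L\ge\beta/2$. The probability that $i\in P_j$ is less than $\theta/L=\beta/4$. Bayes' rule proves \eqref{eq:noise}.

Call a realization of the values and all the samples a \emph{world}. Let $\omega^0$ be the real world. For $j=1,\dots,L$, draw $\omega^j$ afresh from the conditional law of a world given that its view $O_j$ equals $O_j(\omega^{j-1})$. All these worlds have the same law. Put $\tilde R_j=R_j(\omega^{j-1})$.

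The set $H\cap X_j$ is the same in $\omega^0,\dots,\omega^{j-1}$, and $O_{j-1}$ reveals nothing about the coins of $R_j$. So, given the real values and $H$, the sets $\tilde R_j$ are independent $\beta$-samples of the real sets $H\cap X_j$. Since $\beta\le1/L$, we can couple them with the random prices so that $J_i$ is the first level with $i\in\tilde R_j$, whenever there is one. The sets $P_j(\omega^L)$ are disjoint and their union is feasible. Hence
\[
\RP\ge\sum_jw_j\E|P_j(\omega^L)\cap\tilde R_j| .
\]
Now $P_j(\omega^L)\subseteq Y_j(\omega^L)=Y_j(\omega^{j-1})$, and $\omega^L$ is independent of $\omega^{j-1}$ given $O_j(\omega^{j-1})$. By \eqref{eq:noise}, the $j$-th expectation is at least $\frac12(\E|P_j|-\E|Y_j\cap C_j|)$. Apply \eqref{eq:lists}.
\end{proof}

\subsection{A descending mechanism}

The mechanism does not know $A$, so it must choose the lists itself. For a reference law $\nu$ and $t>0$, define the soft maximum
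\begin{equation}\label{eq:gibbs}
\sm^t_x f(x)=t\ln\E_{x\sim\nu}e^{f(x)/t}=\max_\mu\big(\E_\mu f-t\KL(\mu\|\nu)\big).
\end{equation}
The second equality is the Gibbs variational principle. The maximum is attained by the \emph{tilted law} $\mu(x)\propto\nu(x)e^{f(x)/t}$. Soft maxima with the same $t$ commute.

The mechanism draws $H$, splits the other bidders uniformly into a sample $S$ and a market $M$, and learns the values in $H\cup S$. Let $t_j=20w_j$. The reference law of a list $y_j$ is that of a $\beta$-sample of $H\cap X_j$. The reference law of the set $Z$ below is that of a $\frac12$-sample of $S$.

For lists $y=(y_1,\dots,y_L)$ let $Q_\ell=(C_\ell\cap X_\ell)\setminus H$, which depends on the lists only through $y_{\le\ell}$. Define
\begin{align*}
F_j(T,Z,y)&=\max_{T\subseteq B\in\F}\ \sum_{\ell\ge j}w_\ell\Big(|B\cap Z\cap Q_\ell|-\frac{400}{L^2}|Z\cap Q_\ell|\Big),\\
\Phi_j(T,Z)&=\sm^{t_{j+1}}_{y_{j+1}}\cdots\sm^{t_L}_{y_L}F_j(T,Z,y),\\
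\Psi_j(T)&=\sm^{t_j}_Z\Phi_j(T,Z).
\end{align*}
These are $-\infty$ when $T\notin\F$. The last two depend on $y_{\le j}$, and the mechanism can evaluate $\Psi_j$. It starts with $T=\emptyset$ and runs rounds $j=1,\dots,L$.
\begin{enumerate}
\item Draw $y_j$ from its reference law tilted by $e^{\Psi_j(T)/t_j}$.
\item While some $i\in(C_j\cap M)\setminus T$ has not been asked in this round and satisfies
\[
\Psi_j(T+i)\ge\Psi_j(T)-2t_j\ln L,
\]
ask the first such bidder whether $v_i\ge w_j$. If she says yes, add her to $T$.
\end{enumerate}
The set $T$ remains feasible and is served at the end. Let $T_j$ be the bidders added in round $j$, let $n_j=\E|T_j|$, and let $N=\sum_jw_jn_j$. The expected welfare is at least $N$.

\begin{lemma}\label{le:pred}
$8100\ln L\cdot N\ge10\,\PRED-\OPT$.
\end{lemma}
\begin{proof}
Let $V_j=\sm^{t_j}_{y_j}\Psi_j(T)$ at the start of round $j$, and let $V_{L+1}=0$.

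To bound $V_1$, apply \eqref{eq:gibbs} with the lists $Y_j$ of the experiment, the reference law for $Z$, and $B=A$. Each bidder belongs to $Z$ with probability $1/8$. Each bidder of $H\cap A_j$ adds at most $2\theta\ln L$ to the divergence of $Y_j$. Using \eqref{eq:size},
\begin{equation}\label{eq:start}
\E V_1\ge\Big(\frac18-\frac{50}L\Big)\PRED-20\theta\ln L\cdot\OPT\ge\frac{\PRED}{10}-\frac{\OPT}{100}.
\end{equation}

We now follow round $j$. Let $k_j$ be the expected divergence of the law used in Step~1 from its reference law. Step~1 takes the potential from $V_j$ to $\Psi_j(T)$, an expected increase of $t_jk_j$. Step~2 decreases it by at most $2t_jn_j\ln L$ in expectation.

From here on $T$ is the set at the end of the round. For the analysis, draw $Z$ from the tilted law $\mu$ in the definition of $\Psi_j(T)$. Let $d_j$ be its expected divergence from the reference law, and put
\[
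q_j=\E|Q_j|/L^2,\qquad z_j=\E|Z\cap Q_j|/L^2,\qquad
r_i(Z)=e^{(\Phi_j(T+i,Z)-\Phi_j(T,Z))/t_j}\in[0,1].
\]

\begin{claim}\label{cl:drop}
$\E V_{j+1}\ge\E\Psi_j(T)+w_j\big(10d_j+400z_j-2\E\sum_{i\in(S\setminus Z)\cap Q_j}r_i(Z)\big)$.
\end{claim}
\begin{proof}
Given $Z$, draw $y_{j+1},\dots,y_L$ from the successive tilted laws in $\Phi_j(T,Z)$. Let $B$ attain $F_j$, and let $b_i(Z)=\Pr[i\in B]$. We have
\[
V_{j+1}=\sm_Z^{t_j/2}\sm^{t_{j+1}}_{y_{j+1}}\cdots\sm^{t_L}_{y_L}F_{j+1},
\]
where $F_{L+1}=0$. Using the same laws and the same $B$ in \eqref{eq:gibbs} gives
\[
\E V_{j+1}\ge\E\Psi_j(T)+w_j\Big(10d_j+400z_j-\E\sum_{i\in Z\cap Q_j}b_i(Z)\Big).
\]

Next, $b_i(Z)\le r_i(Z)$. To see this, let $\Delta\le0$ be the change in value caused by replacing $T$ with $T+i$, after some of the lists are fixed. We show by backward induction that $e^{\Delta/t}$ is at least the conditional probability of $i\in B$, whenever $t$ is at least every remaining $t_\ell$. When all lists are fixed, $i\in B$ implies $\Delta=0$. Just before $y_\ell$ is drawn, $e^{\Delta/t_\ell}$ is the average, under the tilted law, of the same quantity after it is drawn. Increasing $t$ only increases $e^{\Delta/t}$, which completes the induction.

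Finally, $\mu(Z)r_i(Z)$ is proportional to $e^{\Phi_j(T+i,Z)/t_j}$, and deleting one bidder from $Z$ changes $\Phi_j$ by at most $2w_j$. So $\mu(Z)r_i(Z)\le2\mu(Z-i)r_i(Z-i)$ for $i\in Z$. Sum over $Z$ and $i$.
\end{proof}

\begin{claim}\label{cl:fit}
Let $D_j=d_j+\sum_{\ell\le j}(k_\ell+2n_\ell\ln L+2q_\ell)$. Then
\[
\E\sum_{i\in(S\setminus Z)\cap Q_j}r_i(Z)\le q_j+\sum_{\ell\le j}n_\ell+2D_j,
\qquad q_j\le8z_j+\frac{8D_j}{L^2}.
\]
\end{claim}
\begin{proof}
Condition on $v$ and $H$, and let $\Gamma=(y_1,T_1,\dots,y_j,T_j)$. Compare the law of $\Gamma$ given $S$ with the law that draws each list from its reference law and each $T_\ell$ as an $L^{-2}$-sample of $Q_\ell$. The latter does not depend on $S$. The chain rule gives $I(S;\Gamma\mid v,H)\le D_j-d_j$.

Consider the product law that puts each bidder outside $H$ in $M$, $S\setminus Z$ or $Z$ with probabilities $\frac12,\frac14,\frac14$. The law of $(S,Z)$ given $(v,H,\Gamma)$ has expected divergence at most $D_j$ from it. By \eqref{eq:gibbs}, $\E f\le D_j$ whenever $e^f$ has mean at most $1$ under the product law for every fixed $(v,H,\Gamma)$.

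Both $Q_j$ and the functions $r_i(\cdot)$ are determined by $(v,H,\Gamma)$. We may therefore take
\[
f=\frac12\Big(\sum_{i\in(S\setminus Z)\cap Q_j}r_i(Z)-\sum_{i\in M\cap Q_j}r_i(Z)\Big)
\qquad\text{or}\qquad f=\frac{|Q_j|}8-|Z\cap Q_j| .
\]
For the first choice, condition on $Z$ and use $\frac13e^{r/2}+\frac23e^{-r/2}\le1$ on $[0,1]$. For the second, use $e^{1/8}(\frac34+\frac1{4e})\le1$. The second choice proves the second inequality.

For the first inequality it remains to bound the sum over $M\cap Q_j$. A bidder in $(M\cap Q_j)\setminus T$ was not asked in this round, since she would have said yes. Step~2 has ended, so
\[
\E_\mu r_i(Z)=e^{(\Psi_j(T+i)-\Psi_j(T))/t_j}<L^{-2}.
\]
The bidders in $T$ contribute at most $|T|$ in total.
\end{proof}

Write $k,d,q,z,D$ for the sums of $k_j,d_j,q_j,z_j,D_j$ weighted by $w_j$. Adding the changes in all rounds and using \eqref{eq:geo},
\[
\E V_1\le(40\ln L+4)N+2q+4D-20k-10d-400z .
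\]
Also $D\le d+2k+4N\ln L+4q$ and $q\le8z+8D/L^2$. It follows that $D\le2d+4k+8N\ln L+64z$, and
\[
2q+4D\le16z+5D\le10d+20k+40N\ln L+336z .
\]
Thus $\E V_1\le81N\ln L$. Together with \eqref{eq:start}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:free}]
Decompose
\[
\OPT=(10\,\PRED-\OPT)+(2\,\OPT-10\,\PRED).
\]
Lemmas~\ref{le:pred}, \ref{le:unpred} and~\ref{le:sum} give the ratio $\lambda=8100\ln L+8/\theta=O(\log L)$ for every prior on the grid. There are finitely many grid profiles and finitely many deterministic allocation rules arising from our three roles. Apply the minimax theorem to the payoff ``welfare minus $\OPT(v)/\lambda$''. It yields one distribution over such mechanisms that is $\lambda$-competitive on every grid profile. Lemma~\ref{le:grid} completes the proof.
\end{proof}

\section{Lower bound}

\begin{theorem}\label{th:lower}
For all large $n$ there are a downward-closed $\F$ and an i.i.d.\ prior for which every randomized OSP mechanism has competitive ratio $\Omega(\log\log n/\log\log\log n)$.
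\end{theorem}

It suffices to consider deterministic mechanisms. In this section the values are $w_1>\dots>w_{L+1}$, with $L$ and $w_t$ specified below.

A \emph{test procedure} keeps an interval of possible values for each bidder. A \emph{level-$t$ test} asks whether $v_i\ge w_t$, and is allowed only when the interval has at least two values. It is declared to be of one of two kinds.
\begin{itemize}
\item An \emph{up-test} requires the lower end to be $w_{t+1}$. If the answer is no, the bidder must lose.
\item A \emph{down-test} requires the upper end to be $w_t$. If the answer is yes, the bidder must win.
\end{itemize}
After at most $nL$ tests the procedure outputs a feasible set that respects these obligations.

\begin{lemma}\label{le:tests}
The allocation of every deterministic OSP mechanism is computed by a test procedure.
\end{lemma}
\begin{proof}
Suppose values $a<b$ of bidder $i$ choose different actions at a history $u$. Take any two profiles through $u$ in which she has these values, with allocations $x,x'$ and payments $p,p'$. OSP gives $ax-p\ge ax'-p'$ and $bx'-p'\ge bx-p$, so $x\le x'$. Hence either $a$ loses in all profiles through $u$, or $b$ wins in all of them.

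Simulate the game, keeping every interval inside the set of values consistent with the current history. When $i$ moves and her interval has at least two values, make an up-test if its lowest value always loses, or a down-test if its highest value always wins. Repeat as long as possible. If at least two values remain, the two ends choose the same action. An interior value choosing another action would both always win and always lose. So her action is determined, and the simulation continues.
\end{proof}

\subsection{The environment}

Let $L$ be a large integer and put
\[
n=L^{6(L+1)},\qquad\eta=L^{-6},\qquad\mu_t=L^{5t},\qquad w_t=1/\mu_t,\qquad
\gamma=\Big\lfloor\frac{\ln L}{4\ln\ln L}\Big\rfloor .
\]
The values are i.i.d.\ with $\Pr[v_i\ge w_t]=\eta^{L+1-t}$ for $1\le t\le L+1$. Let $X_t=\{i:v_i\ge w_t\}$ and $X_0=\emptyset$. Note that
\begin{equation}\label{eq:mean}
\E[v_i\mid v_i\ge w_t]\le w_t(1+L^{-1}+L^{-2}+\cdots)\le2w_t .
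\end{equation}

We use a tree of depth $L$ whose nodes are labelled by sets of bidders. The root is $[n]$. A node at depth $t-1$ has $L^{\mu_t}$ children, each an independent $\frac1L$-sample of it. A set is feasible if it is contained in a leaf. A typical node at depth $t$ contains $\mu_t$ bidders of $X_t$, while the best child of each parent contains $\gamma\mu_t$. Exploiting this gap requires many up-tests, which eliminate bidders needed at the lower values.

Let $W$ be a node at depth $t$ with parent $U$. We call $W$ \emph{unbalanced} for $P\subseteq X_{t+1}$ if
\[
\big|\,\eta|P\cap W|-\eta|P\cap U|/L\,\big|>\mu_t/L .
\]
We call $U$ \emph{lucky} for $P\subseteq X_t$ if $|P\cap U|\le\sqrt L\mu_t$ and some child of $U$ contains at least $12\mu_t$ bidders of $P$. The next two lemmas are proved in the appendix.

\begin{lemma}\label{le:tree}
There is a tree such that, with probability at least $1-1/(2n)$ over the values, the following hold for all $1\le t\le L$ and all nodes $W$ at depth $t$ with parent $U$.
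\begin{enumerate}
\item[(a)] $L\mu_t/2\le|X_t\cap U|\le2L\mu_t$, \ $\eta|X_{t+1}\cap U|\le2L\mu_t$, \ $\eta|X_{t+1}\cap W|\le2\mu_t$, and $|X_t\cap W|\le\mu_t\ln L$.
\item[(b)] Some child of $U$ contains $X_{t-1}\cap U$ and at least $\gamma\mu_t$ bidders of $X_t$.
\item[(c)] For each $P\subseteq X_{t+1}$, fewer than $n$ nodes at depth $t$ are unbalanced. For each $P\subseteq X_t$, fewer than $n$ nodes at depth $t-1$ are lucky.
\end{enumerate}
\end{lemma}

Fix this tree. Following the children in (b) leads to a leaf with at least $\gamma\mu_t$ bidders of each $X_t$. Its welfare is at least $\sum_{t\le L}(w_t-w_{t+1})\gamma\mu_t\ge\gamma L/2$. Hence
\begin{equation}\label{eq:opt}
\OPT\ge\gamma L/3 .
\end{equation}

\subsection{The welfare of a test procedure}

Fix a procedure. Time $s\in\{0,\dots,nL\}$ counts its tests, with empty steps added at the end. For a vector of \emph{deadlines} $\tau\in\{0,\dots,nL\}^L$, set $E_{L+1}=[n]$ and define, for $t=L,\dots,1$,
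\begin{align*}
P_t(s)&=\{i\in E_{t+1}: i\text{ has had a level-$t$ up-test by time }s\}, & P_t&=P_t(\tau_t),\\
E_t(s)&=P_t(\min(s,\tau_t))\cap X_t, & E_t&=E_t(nL),\\
D_t(s)&=\{i\in X_{t+1}: i\text{ has had a level-$t$ down-test by time }s\}.
\end{align*}
Thus $E_t$ consists of the bidders who passed the up-tests at levels $L,\dots,t$, each by its deadline. A node at depth $t$ is \emph{flagged at time $s$} if it is unbalanced for $P_t(s)$ or $D_t(s)$, or if $t<L$ and it is lucky for $E_{t+1}(s)\setminus P_t(s)$. Flags at depth $t$ depend on $\tau$ only through $\tau_{t+1},\dots,\tau_L$.

\begin{lemma}\label{le:adaptive}
With probability at least $1-1/n$, properties (a)--(c) hold and so do the following, for all $\tau$, $t$, $s'\le s$, and $G\in\{D_t(s),\,P_t(s)\setminus P_t(s')\}$.
\begin{enumerate}
\item[(d)] Every node $U$ at depth $t-1$ has $\big||G\cap U\cap X_t|-\eta|G\cap U|\big|\le\mu_t$.
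\item[(e)] Every node $W$ at depth $t$ with $\eta|G\cap W|\le4\mu_t/\sqrt L$ has $|G\cap W\cap X_t|<12\mu_t$.
\item[(f)] If a node $W$ at depth $t$ is flagged at time $s+1$, then the bidders of $W\cap X_t$ whose lower end at time $s$ is below $w_t$ have total value at most $8$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:lower}]
Let $\ell_i$ be the final lower end of bidder $i$. Given the transcript, her value follows the prior restricted to her interval. By \eqref{eq:mean}, the expected welfare is at most twice the expected sum of $\ell_i$ over the winners. We bound this sum when (a)--(f) hold.

Let $U_0\supseteq\dots\supseteq U_L$ be the path to a leaf containing the winners. For $t=L,\dots,1$ in turn, choose the largest $\tau_t$ such that $U_t$ is not flagged at any time up to $\tau_t$. This is possible because nothing is flagged at time zero.

Winners with $\ell_i=w_{L+1}$ contribute at most $w_{L+1}\cdot2\mu_L/\eta=2L$. Call a winner \emph{late} if, for some $t$, her lower end becomes at least $w_t$ only after time $\tau_t$. Then $U_t$ is flagged at time $\tau_t+1$. By (f), late winners contribute at most $8L$. Every other winner with $\ell_i=w_t$ belongs to $D_t(\tau_t)\cap X_t$ or to $E_t\setminus P_{t-1}$, where $P_0=\emptyset$.

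\medskip\noindent\emph{Down-tests.}
Let $G=D_t(\tau_t)$. All of $G\cap X_t$ must win, so it lies in $U_t$ and has size at most $\mu_t\ln L$. By (d), $\eta|G\cap U_{t-1}|\le(\ln L+1)\mu_t$. Since $U_t$ is balanced for $G$, we get $\eta|G\cap U_t|\le(\ln L+2)\mu_t/L$. By (e), these winners contribute at most $12$ for each $t$.

\medskip\noindent\emph{Up-tests.}
Put
\[
\alpha_t=\frac{|E_t\cap U_{t-1}|}{L\mu_t}\le2,\qquad
\delta_t=\frac{|(E_t\setminus P_{t-1})\cap U_{t-1}|}{L\mu_t}.
\]
For $t\ge2$, the identity $L\mu_t=\mu_{t-1}/\eta$, balance of $U_{t-1}$, and (d) give
\[
\alpha_t-\delta_t=\frac{\eta|P_{t-1}\cap U_{t-1}|}{\mu_{t-1}}
\ge\frac{\eta|P_{t-1}\cap U_{t-2}|}{L\mu_{t-1}}-\frac1L\ge\alpha_{t-1}-\frac2L .
\]
Also $\delta_1=\alpha_1$, so $\sum_t\delta_t\le4$. At most $4\sqrt L$ levels have $\delta_t>1/\sqrt L$. By (a), these levels and level $1$ contribute at most $\ln L$ each.

For any other level, let $s=\tau_{t-1}$ and split $E_t\setminus P_{t-1}$ into
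\[
E_t(s)\setminus P_{t-1}(s)\qquad\text{and}\qquad E_t\setminus E_t(s).
\]
Each part has at most $\sqrt L\mu_t$ bidders in $U_{t-1}$. The first has fewer than $12\mu_t$ in $U_t$, since $U_{t-1}$ is not lucky for it. The second equals $G\cap X_t$ for $G=P_t(\tau_t)\setminus P_t(\min(s,\tau_t))$. By (d), $\eta|G\cap U_{t-1}|\le(\sqrt L+1)\mu_t$. Balance of $U_t$ at both times gives
\[
\eta|G\cap U_t|\le(\sqrt L+3)\mu_t/L\le4\mu_t/\sqrt L .
\]
By (e), the second part also has fewer than $12\mu_t$ bidders in $U_t$. So this level contributes at most $24$.

\medskip
The total is at most $46L+(4\sqrt L+1)\ln L\le47L$. The event that (a)--(f) fail adds at most $1$ to its expectation. Thus the expected welfare is at most $96L$, and by \eqref{eq:opt} the ratio is at least $\gamma/288$. Since $\ln L=\Theta(\log\log n)$, this is the claimed bound. For other $n$, take the largest admissible $L$ and add bidders who cannot be served.
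\end{proof}

\appendix

\section{Proofs of Lemmas~\ref{le:tree} and~\ref{le:adaptive}}

There are at most $L^{2\mu_t}$ nodes at depth $t$, and $\ln n=O(L\log L)$. Besides the usual Chernoff bounds, we use the following tail bound. If each of $m$ trials succeeds with conditional probability at most $p$, then the probability of at least $y$ successes is at most $(emp/y)^y$.

\begin{proof}[Proof of Lemma~\ref{le:tree}]
We show that the failure probability over both the tree and the values is $o(1/n)$. Averaging then gives the required tree.

(a) The four set sizes are binomial with means $L\mu_t$, $L\mu_t/\eta$, $\mu_t/\eta$ and $\mu_t$. Each of the first three bounds fails at a given node with probability at most $2e^{-L\mu_t/8}$. The fourth fails with probability at most $(e/\ln L)^{\mu_t\ln L}\le L^{-3\mu_t}$. Take a union bound over the nodes.

For (b) and (c), condition on the values and on the tree down to depth $t-1$, and assume the bounds of (a) for these nodes. The nodes at depth $t$ are then independent.

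(b) A child contains $X_{t-1}\cap U$ with probability at least $L^{-\mu_{t-1}\ln L}$. Fix $m=\lceil L\mu_t/2\rceil$ bidders of $X_t\cap U$, and let $y=\gamma\mu_t$. The child contains at least $y$ of them with probability at least
\[
\binom my L^{-y}(1-1/L)^m\ge(2\gamma)^{-\gamma\mu_t}e^{-\mu_t}\ge L^{-\mu_t/4}e^{-\mu_t}.
\]
Conditioning on the first event only helps the second. So a child is suitable with probability at least $L^{-\mu_t/2}$. All children of $U$ fail with probability at most $\exp(-L^{\mu_t/2})$, and a union bound applies.

(c) For fixed $P\subseteq X_{t+1}$, the size $|P\cap W|$ is binomial with mean at most $2\mu_t/\eta$. So $W$ is unbalanced with probability at most $2e^{-L^4\mu_t/6}$. For fixed $P\subseteq X_t$, a node $U$ is lucky with probability at most
\[
L^{\mu_t}\Big(\frac e{12\sqrt L}\Big)^{12\mu_t}\le L^{-5\mu_t}.
\]
In both cases the events for different nodes are independent, and their probabilities sum to at most $1/4$. At least $n$ of them occur with probability at most $4^{-n}$. There are at most $2^n$ sets $P$.
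\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:adaptive}]
There are $\exp(O(L^2\log L))$ choices of $(\tau,t,s,s')$. Fix one, condition on $X_{t+1}$, and assume the bounds in (a) that involve only $X_{t+1}$. Given any history, the values remain independent. A level-$t$ test on a bidder of $X_{t+1}$ gets the answer yes with conditional probability between $\eta/(1+\eta)$ and $\eta$. Each bidder has at most one such test, and her membership in $G$ is determined before she answers it.

(d) The sum of the conditional success probabilities over $G\cap U$ is at most $2L\mu_t$. It differs from $\eta|G\cap U|$ by at most $2\eta L\mu_t\le\mu_t/2$. Freedman's inequality~\cite{Fre75} says that a martingale with increments bounded by $1$ and total conditional variance at most $V$ deviates by $x$ with probability at most $2\exp(-x^2/(2V+2x))$. So (d) fails at a given node with probability at most
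\[
2e^{-\mu_t/(20L)}=2e^{-L^4\mu_{t-1}/20}.
\]
There are at most $L^{2\mu_{t-1}}$ such nodes.

(e) Apply the tail bound to the first $\lfloor4\mu_t/(\eta\sqrt L)\rfloor$ tested members of $G\cap W$. The failure probability at a given node is at most $(e/(3\sqrt L))^{12\mu_t}\le L^{-6\mu_t}$. There are at most $L^{2\mu_t}$ such nodes.

(f) Condition also on the first $s$ tests. They determine the next test, and with $X_{t+1}$ they determine the nodes at depth $t$ that are flagged at time $s+1$. We need only consider the first $3n$ flagged nodes, since there are no more when (c) holds.

Fix one such node $W$. It contains at most $2\mu_t/\eta$ bidders of $X_{t+1}$. For each of them whose lower end is below $w_t$, the variable $v_i\mathbf 1_{v_i\ge w_t}$ has mean at most $2\eta w_t$, by \eqref{eq:mean}. These variables are independent and lie in $[0,L^{-5}]$, and their sum has mean at most $4$. The sum exceeds $8$ with probability at most $e^{-L^5}$.

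Summing over all nodes and choices gives failure probability $o(1/n)$. Adding the failure probability in Lemma~\ref{le:tree} completes the proof.
\end{proof}

\end{document}
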